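\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}

\begin{document}
\title{Radiation part and bubble size of type II blow-up solutions to the energy critical wave equation in the 3D radial case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A radial type II blow-up solution of the focusing quintic wave equation in $\Rm^3$ is asymptotically the sum of a concentrating ground state and a free wave. R.~Shen showed that the free wave cannot be zero. We prove that it determines the sign and the size of the bubble through an explicit formula, with no assumption beyond finite energy. This gives a necessary sign condition on the free wave and an optimal lower bound for its local energy. The strict form of the sign condition is also sufficient. We then find all possible scale functions, in finite and in infinite time: up to a factor $1+o(1)$, they are those whose square root has a square integrable derivative. Finally, for smooth radial data the blow-up rate is either an even power of the remaining time or faster than every power.
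\end{abstract}

\section{Introduction}

\subsection{Background}

We study real-valued radial solutions of
\[
 \left\{\begin{array}{ll} \partial_t^2 u - \Delta u = u^5, & (x,t) \in \Rm^3 \times \Rm;  \\ (u,u_t)|_{t=0} = (u_0,u_1)\in \dot{H}^1\times L^2. & \end{array} \right. \qquad \hbox{(CP1)}
\]
As usual, $\vec u=(u,u_t)$ is continuous in $\dot H^1\times L^2$ and $u\in L^5L^{10}$ on compact time intervals. We speak of type II blow-up if the maximal time $T_+$ is finite and $\vec u(t)$ stays bounded as $t\to T_+$.

\paragraph{Soliton resolution} The nonzero radial stationary solutions are the ground states $\pm W_\lambda$, where
\[
 W(x)=\left(\frac13+|x|^2\right)^{-1/2},\qquad W_\lambda(x)=\lambda^{-1/2}W(x/\lambda).
\]

\begin{theorem}[Duyckaerts-Kenig-Merle \cite{se}]\label{thm DKM}
Let $u$ be a radial solution which is of type II or has $T_+=+\infty$. There exist a radial finite-energy free wave $u_L$, an integer $J\geq 0$, signs $\zeta_j$ and scales $\lambda_j(t)>0$ such that
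\[
 \vec u(t)=\sum_{j=1}^J\zeta_j(W_{\lambda_j(t)},0)+\vec u_L(t)+o(1)\quad\hbox{in }\dot H^1\times L^2,\qquad t\to T_+,
\]
and $\lambda_{j+1}/\lambda_j\to0$. If $T_+<\infty$, then $J\geq1$ and $\lambda_1(t)=o(T_+-t)$. If $T_+=\infty$, then $\lambda_1(t)=o(t)$.
\end{theorem}

\paragraph{The radiation part} We call $u_L$ the radiation part of $u$. Shen \cite{pure} proved that $u_L\neq0$ for every radial type II blow-up solution; the case $J=1$ goes back to Duyckaerts-Merle \cite{threshold} and Jendrej \cite{uLlambda}. Shen \cite{multi} later proved that $J\leq1$ always holds. For sufficiently regular $u_L$, Jendrej \cite{uLlambda} obtained bounds on the blow-up speed and a restriction on the sign of $u_L$ at the blow-up point.

\paragraph{Known scale functions} The rates $\lambda_1=(T_+-t)^\mu$, $\mu>1$, were constructed by Krieger-Schlag-Tataru \cite{KST} and Krieger-Schlag \cite{KS}, and oscillating variants by Donninger-Huang-Krieger-Schlag \cite{DHKS}. For $T_+=\infty$, Donninger-Krieger \cite{DK} obtained $\lambda_1=t^\mu$ with $|\mu|$ small, and Pillai \cite{pillai} a further class of scales. Kadar \cite{kadar} recently constructed smooth one-bubble blow-up solutions with even exponents $\mu$. He also records the expectation that the rates of smooth one-bubble solutions are quantized.

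\subsection{Main topic and results}

We ask which free waves occur as the radiation part of a type II blow-up solution, and what they say about the bubble. Given a radial finite-energy free wave $u_L$ and $T_+<\infty$, let $v$ be the local solution of (CP1) with $\vec v(T_+)=\vec u_L(T_+)$. Writing $v=v(r,t)$, we define for small $\tau>0$
\[
 A(\tau)=\tau\, v\left(\frac\tau2,\,T_+-\frac\tau2\right),\qquad A^*(\tau)=\sup_{0<s\leq\tau}|A(s)|.
\]
These functions depend on $u_L$ alone. With $u_L$ in place of $v$, the first one would equal $\int_{T_+-\tau}^{T_+}u_L(0,t)\dd t$. Our main result is

\begin{theorem}\label{thm law}
Let $u$ be a radial type II blow-up solution to (CP1). Then $J=1$, $A^*(\tau)>0$ for all small $\tau>0$, and
\[
 \zeta_1\lambda_1(T_+-\tau)^{1/2}=A(\tau)+o\big(A^*(\tau)\big),\qquad \tau\to0^+.
\]
In particular $\liminf_{\tau\to0^+}\zeta_1A(\tau)/A^*(\tau)\geq0$.
\end{theorem}

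Since $u_L=0$ gives $A^*=0$, this contains the main theorem of \cite{pure}. The assertion $J=1$ is due to \cite{multi}; we give a short independent proof. The strict form of the last inequality is sufficient for blow-up.

\begin{theorem}\label{thm converse}
Let $u_L$ be a radial finite-energy free wave, $T_+<\infty$ and $\zeta\in\{\pm1\}$. Assume that $A^*(\tau)>0$ for small $\tau>0$ and $\liminf_{\tau\to0^+}\zeta A(\tau)/A^*(\tau)>0$. Then some radial solution, defined for $t<T_+$ close to $T_+$, has a type II blow-up at $T_+$ with radiation part $u_L$. It satisfies $\zeta_1=\zeta$ and $\lambda_1(T_+-\tau)=(1+o(1))A(\tau)^2$.
\end{theorem}

The two theorems yield a sharp quantitative form of the statement $u_L\neq0$.

\begin{corollary}\label{cor energy}
For a radial type II blow-up solution let $(v_0,v_1)=\vec u_L(T_+)$. Then
\[
 \int_0^\tau\left(|\partial_r(rv_0)|^2+|rv_1|^2\right)\dd r\geq\left(\frac12-o(1)\right)\frac{\lambda_1(T_+-\tau)}{\tau},\qquad\tau\to0^+,
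\]
and the constant $1/2$ is optimal.
\end{corollary}

The same method classifies the scale functions, and the blow-up solutions themselves. Below, $\alpha$ is always positive and locally absolutely continuous.

\begin{theorem}\label{thm rates}
Let $\lambda_1$ be a positive function defined for $t<T_+$ close to $T_+$.
\begin{itemize}
\item[(a)] If $T_+<\infty$, then $\lambda_1$ is the scale of a radial type II blow-up solution if and only if $\lambda_1=(1+o(1))\alpha^2$, where $\alpha'\in L^2$ near $T_+$ and $\alpha(t)\to0$ as $t\to T_+$.
\item[(b)] If $T_+=\infty$, then $\lambda_1$ is the scale of a radial global one-bubble solution if and only if $\lambda_1=(1+o(1))\alpha^2$, where $\alpha'\in L^2$ near $+\infty$.
\item[(c)] Near $T_+<\infty$, the traces $u(0,t)$ of radial type II blow-up solutions are exactly the functions $\pm\sqrt3/\alpha+\beta$, with $\alpha$ as in (a) and $\beta\in L^2$. The trace determines $u$ in the cone $|x|\leq T_+-t$ near its tip.
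\end{itemize}
\end{theorem}

\begin{theorem}\label{thm smooth}
If a radial type II blow-up solution has $C^\infty$ initial data, then either
\[
 \lambda_1(t)=(c+o(1))(T_+-t)^{2k}
\]
for some $c>0$ and some integer $k\geq1$, or $\lambda_1(t)=O((T_+-t)^k)$ for every $k$.
\end{theorem}

\begin{remark}
If $v$ is continuous and nonzero at $(0,T_+)$, then $u_L$ is a radiation part, and necessarily $\lambda_1(t)=(1+o(1))v(0,T_+)^2(T_+-t)^2$. On the other hand, a free wave with $A(\tau)=\tau^2\sin\log\tau+o(\tau^2)$ is never a radiation part.
\end{remark}

\begin{remark}
The scale $\tau|\log\tau|^{-\gamma}$, $\tau=T_+-t$, occurs if and only if $\gamma>1$. Indeed, (a) and Hardy's inequality force $\int_0\lambda_1\tau^{-2}\dd\tau<\infty$. In infinite time, every power $t^\mu$ with $\mu<1$ occurs. We construct these solutions in the energy class and claim no further regularity.
\end{remark}

\begin{remark}
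Our theorems do not decide whether an individual free wave with $\liminf\zeta A/A^*=0$ is a radiation part. However, the necessary condition is exact to leading order. Let $f\in H^1$ satisfy $f(0)=0$, $f^*>0$ and $\liminf f/f^*\geq0$. Apply Theorem \ref{thm rates}(a) to $\alpha(T_+-\tau)=|f(\tau)|+\tau f^*(\tau)$, and then Theorem \ref{thm law}. This gives a blow-up solution with $A=f+o(f^*)$.
\end{remark}

\begin{remark}
Radial symmetry is essential. Without it, Kadar \cite{kadar} constructed smooth multi-bubble solutions with a continuum of rates, and Chen-Holmer-Shen \cite{CHS} constructed blow-up with two concentric bubbles.
\end{remark}

\subsection{General idea}

The function $\psi=ru$ solves a wave equation on the half-line. In this variable a bubble is a boundary layer of width $\lambda$ and height $\alpha=\lambda^{1/2}$.

\paragraph{Evolution in the radial variable} We prescribe $\alpha(t)$ and $u(0,t)$ and solve the equation outwards in $r$. Exchanging the two variables is a classical device in one dimension. Here it has the advantage that the unstable mode of $W$ plays no role. The maximal function makes the estimates uniform in $\lambda(t)$, even where $\lambda$ vanishes. Its use for radial waves goes back to Klainerman-Machedon \cite{KlMa}, and it is also a tool in \cite{pure}.

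\paragraph{The reverse estimate} Near a ground state, the incoming wave controls $\|\alpha'\|_{L^2}$. For constant $\lambda$ this follows from the Fourier transform in time. We then freeze the slowly varying scale, in the spirit of Metcalfe-Sterbenz-Tataru \cite{MST}.

\paragraph{Reflection at the bubble} Testing the equation against the zero resonance shows that
\[
 2\psi(r,t)\approx\alpha(t+r)+\alpha(t-r),\qquad r\gg\lambda(t).
\]
Thus the bubble turns the Dirichlet condition into a Neumann condition. On the light cone this relation is Theorem \ref{thm law}. For power rates the corresponding matching condition appears in the construction of \cite{kadar}. An estimate of $\lambda_1^{1/2}$ by the integral of a different radiation profile was proved in \cite{pure} under the assumption $u_L=0$.

\paragraph{Prescribed radiation} For Theorem \ref{thm converse} we use a shooting and compactness scheme, as in C\^ote-Martel-Merle \cite{CMM} and Jendrej \cite{5dtypeII}; see also Jendrej-Lawrie-Rodriguez \cite{JLR} for wave maps. The reflection formula controls the scale, so no refined approximate solution is needed.

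\subsection{Structure of this work}
Section 2 contains notations and basic estimates, and Section 3 the linear theory. In Section 4 we treat solutions close to a ground state. Theorem \ref{thm law} is proved in Section 5. The constructions are in Section 6, and smooth solutions are discussed in Section 7.

\section{Preliminary results}

\paragraph{Notations} Implicit constants are absolute unless we say otherwise. We write $\langle y\rangle=(1+y^2)^{1/2}$, and $\mathbf M$ for the uncentered maximal operator on $\Rm$.

\paragraph{Local theory} We use the standard local theory (see \cite{kenig}): the small data theory, continuous dependence, finite speed of propagation, persistence of regularity, and continuation as long as the $L^5L^{10}$ norm is finite. By H\"older's inequality,
\begin{equation}\label{interp}
 \|u\|_{L^5L^{10}}^5\leq\|u\|_{L^2L^\infty}^2\|u\|_{L^\infty L^6}^3 .
\end{equation}
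A radial type II blow-up solution agrees with $v$ in $|x|\geq T_+-t$ for $t$ near $T_+$; see \cite[Section 3]{small}.

\subsection{Reduction to the half-line}

Multiplication by $r$ identifies the radial energy space with the space $\Hc$ of pairs such that $\psi_0(0)=0$ and
\[
 \|(\psi_0,\psi_1)\|_\Hc^2=\int_0^\infty(|\psi_0'|^2+|\psi_1|^2)\dd r<\infty.
\]
We write $\Hc_R$ when the integral is restricted to $(0,R)$. For $\psi=ru$, (CP1) is the case $F=0$ of
\begin{equation}\label{eq psi}
 \psi_{tt}-\psi_{rr}=r^{-4}\psi^5+F,\qquad\psi(0,t)=0.
\end{equation}
Let $Q(y)=yW(y)$, $V=5W^4$, $L=-\partial_y^2-V$ and
\[
 Z=Q-2yQ'=y\left(y^2-\tfrac13\right)\left(y^2+\tfrac13\right)^{-3/2}.
\]
Then $LZ=0$, $Z(0)=0$ and
\begin{equation}\label{decay}
 |Q-1|+|Z-1|\lesssim\langle y\rangle^{-2},\qquad yV+|Q'|+|Z'|\lesssim\langle y\rangle^{-3}.
\end{equation}
The letters $\alpha$ and $\lambda$ (without index) are always related by $\lambda=\alpha^2$. We put
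\[
 Q_\alpha=\alpha Q(r/\lambda)=rW_\lambda,\qquad Z_\lambda=Z(r/\lambda)=\partial_\alpha Q_\alpha,\qquad V_\lambda=\lambda^{-2}V(r/\lambda),
\]
with the convention $Q_0=V_0=0$, $Z_0=1$. We fix $\varphi\in C_c^\infty((1,2))$ with $\int Z\varphi=1$.

Given a solution of \eqref{eq psi} and a positive Lipschitz function $\alpha(t)$, set
\[
 \eps=\psi-Q_{\alpha(t)},\quad\eta=\psi_t,\quad a=\alpha',\quad p=\eta+\eps_r,\quad q=\eta-\eps_r .
\]
Then $\eps_t=\eta-aZ_\lambda$, and with $\beta(t)=\eps_r(0,t)=u(0,t)-\sqrt3/\alpha(t)$ we have
\begin{equation}\label{system}
 \left\{\begin{array}{l}
 (\partial_t-\partial_r)p=V_\lambda\eps-a\,\partial_rZ_\lambda+G,\\
 (\partial_t+\partial_r)q=V_\lambda\eps+a\,\partial_rZ_\lambda+G,\\
 p(0,t)=-q(0,t)=\beta(t).
 \end{array}\right.
\end{equation}
Here $G=N(\eps)+F$ and $N(\eps)=r^{-4}\left[(Q_\alpha+\eps)^5-Q_\alpha^5-5Q_\alpha^4\eps\right]$.

\subsection{Norms along characteristics}

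Consider pairs $U=(p,q)$ on $[0,\infty)\times\Rm$ such that, for almost every $s$, the functions $p(r,s-r)$ and $q(r,s+r)$ are continuous in $r$ and have limits $p_\infty(s)$, $q_\infty(s)$ as $r\to\infty$. Define
\[
 p^\sharp(s)=\sup_r|p(r,s-r)|,\quad q^\sharp(s)=\sup_r|q(r,s+r)|,\quad\|U\|_X=\|p^\sharp\|_{L^2}+\|q^\sharp\|_{L^2}.
\]
This defines a Banach space $X$. To $U\in X$ we associate
\begin{align*}
 &\eta=\frac{p+q}2,& &\eps=\frac12\int_0^r(p-q)\dd r',\\
 &d(t)=\|(\eps,\eta)(t)\|_\Hc,& &m(t)=\sup_{r>0}\frac1r\int_0^r(|p|+|q|)\dd r'.
\end{align*}
By dominated convergence, $(\eps,\eta)\in C(\Rm;\Hc)$. For every nonincreasing $K\geq0$,
\begin{equation}\label{pointwise}
 |\eps|\leq\min\{rm,\,r^{1/2}d\},\qquad\int_0^\infty K(r)(|p|+|q|)\dd r\leq\|K\|_{L^1}\,m .
\end{equation}
Since $m\leq\mathbf Mp^\sharp+\mathbf Mq^\sharp$, we also have
\begin{equation}\label{md}
 \|d\|_{L^\infty}+\|m\|_{L^2}\lesssim\|U\|_X.
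\end{equation}
Let $D$ be a region whose time slices are intervals starting at $r=0$. We define $\|U\|_{X(D)}$ by taking the suprema over points of $D$ only. Then \eqref{pointwise} and \eqref{md} hold in $D$, with $d,m$ computed on the slices of $D$. Source terms are measured by
\[
 \|G\|_S=\sum_\pm\left\|\int_0^\infty|G(r,s\pm r)|\dd r\right\|_{L^2_s}.
\]

\begin{lemma}\label{lemma source}
\begin{itemize}
\item[(a)] $\|G\|_S\lesssim\|G\|_{L^1_tL^2_r}$.
\item[(b)] Let $\lambda(t)\geq0$ be measurable and $K\geq0$ nonincreasing. If $|G|\leq h(t)\lambda^{-1}K(r/\lambda)$, and $G=0$ where $\lambda=0$, then $\|G\|_S\lesssim\|K\|_{L^1}\|h\|_{L^2}$.
\item[(c)] At any time at which $d[U],d[\tilde U]\leq1$, we have
\[
 \|N(\eps)-N(\tilde\eps)\|_{L^2_r}\lesssim(m[U]+m[\tilde U])\,m[U-\tilde U].
\]
\end{itemize}
\end{lemma}
\begin{proof}
For (a), parametrize the lines by $t$ and use Minkowski's inequality. For (b), let $0\leq g\in L^2$. Then
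\[
 \iint|G(r,t)|\,g(t\mp r)\dd r\dd t\leq\|K\|_{L^1}\int h\,\mathbf Mg\dd t,
\]
and we conclude by duality. For (c), let $w=\eps/r$ and $\tilde w=\tilde\eps/r$. Then
\[
 |N(\eps)-N(\tilde\eps)|\lesssim r\left(W_\lambda^3+|w|^3+|\tilde w|^3\right)(|w|+|\tilde w|)\,|w-\tilde w|.
\]
Now use \eqref{pointwise} and the embedding $\dot H^1(\Rm^3)\subset L^6$.
\end{proof}

Part (b) applies to the linear terms of \eqref{system}, because
\begin{equation}\label{linear terms}
 |V_\lambda\eps|+|a\,\partial_rZ_\lambda|\lesssim(m+|a|)\,\lambda^{-1}\langle r/\lambda\rangle^{-3}.
\end{equation}
A free wave on the half-line corresponds to $p=g(t+r)$, $q=-g(t-r)$ with $g\in L^2$. Its $X$ norm is therefore comparable to its $\Hc$ norm.

\section{Linear estimates with a varying scale}

In this section $\lambda:\Rm\to[0,\infty)$ is a Lipschitz function with $|\lambda'|\leq\kappa$, where $\kappa$ is a small absolute constant. We regard \eqref{system} as a linear system, understood in integrated form along almost every characteristic. No relation between $a$ and $\lambda$ is assumed.

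\subsection{Solving outwards from the axis}

\begin{proposition}\label{prop outwards}
For $a,\beta\in L^2(\Rm)$ and $\|G\|_S<\infty$, the system \eqref{system} has a unique solution $U\in X$, and
\[
 \|U\|_X\lesssim\|a\|_{L^2}+\|\beta\|_{L^2}+\|G\|_S.
\]
\end{proposition}
\begin{proof}
Let $\mathcal TU$ solve the two transport equations with source $V_\lambda\eps[U]$ and zero values on the axis. By \eqref{md}, \eqref{linear terms} and Lemma \ref{lemma source}, $\mathcal T$ is bounded on $X$. The system reads $U-\mathcal TU=U_0$, where $\|U_0\|_X\lesssim\|a\|_{L^2}+\|\beta\|_{L^2}+\|G\|_S$. By the method of continuity it suffices to prove
\[
 \|U\|_X\lesssim B:=\|U-\theta\mathcal TU\|_X,\qquad U\in X,\ \theta\in[0,1].
\]
Let $R$ be large and $\kappa R\leq1/2$. For $0<y\leq R$ put $D_y=\{r\leq y\lambda(t)\}$ and $X_y=\|U\|_{X(D_y)}$. The function $r-y\lambda(s\pm r)$ is increasing in $r$. Hence the characteristic segments joining a point of $D_y$ to the axis stay in $D_y$, and
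\[
 X_y\leq B+\|\mathbf 1_{D_y}V_\lambda\eps\|_S.
\]
Let $e_y(t)=|\eps(y\lambda(t),t)|/(y\lambda(t))$, and $e_y=0$ where $\lambda=0$. By \eqref{pointwise} and \eqref{md} in $D_y$, we have $\|e_y\|_{L^2}\lesssim X_y$. For $0\leq g\in L^2$, the substitution $r=z\lambda(t)$ gives
\[
 \iint_{D_y}|V_\lambda\eps|\,g(t\pm r)\dd r\dd t=\int_0^yzV(z)\int e_z(t)\,g(t\pm z\lambda(t))\dd t\dd z .
\]
The map $t\mapsto t\pm z\lambda(t)$ has derivative at least $1/2$. By duality,
\[
 \|\mathbf 1_{D_y}V_\lambda\eps\|_S\lesssim\int_0^yzV(z)X_z\dd z.
\]
Since $zV\in L^1$, Gronwall's inequality yields $X_R+\|\mathbf 1_{D_R}V_\lambda\eps\|_S\lesssim B$, uniformly in $R$. Outside $D_R$ we use Lemma \ref{lemma source}(b) with $K(y)=\min\{R^{-3},y^{-3}\}$. This gives $\|U\|_X\lesssim B+R^{-2}\|U\|_X$, and it remains to fix $R$ large.
\end{proof}

\subsection{The reverse estimate}

Now let $\lambda>0$, and define
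\[
 h_1(t)=\lambda^{-2}\int_0^\infty\eps\,\varphi(r/\lambda)\dd r,\qquad h_2(t)=a-\lambda^{-1}\int_0^\infty\eta\,\varphi(r/\lambda)\dd r.
\]
Note that $|h_1|+|h_2-a|\lesssim m$. We begin with a constant scale.

\begin{lemma}\label{lemma frozen}
Let $\lambda>0$ be constant and $R$ sufficiently large. Suppose that $U\in X$ and $a\in L^2$ satisfy \eqref{system} in the strip $\Sigma=[0,R\lambda]\times\Rm$, with $G$ replaced by $F_1$ in the first equation and by $F_2$ in the second. Then, uniformly in $R$ and $\lambda$,
\[
 \|(a,\beta)\|_{L^2}\lesssim\|p(R\lambda,\cdot)\|_{L^2}+\|(h_1,h_2)\|_{L^2}+(R\lambda)^{1/2}\|(F_1,F_2)\|_{L^2(\Sigma)}.
\]
\end{lemma}
\begin{proof}
By scaling we may take $\lambda=1$. For $\xi\in\Rm$ and $(a,\beta)\in\mathbb C^2$ consider the ordinary differential system
\[
 i\xi p-p'=V\eps-aZ',\qquad i\xi q+q'=V\eps+aZ',\qquad 2\eps'=p-q,
\]
with $(p,q,\eps)(0)=(\beta,-\beta,0)$. Since $yV,Z'\in L^1$, Gronwall's inequality gives $\sup(|p|+|q|)\lesssim|a|+|\beta|$, uniformly in $\xi$. In the same way, adding sources to the first two equations changes $p,q$ by at most a constant times their $L^1$ norms. The limit $\ell=\lim_{y\to\infty}e^{-i\xi y}p(y)$ exists, and
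\begin{equation}\label{tail}
 |\ell-e^{-i\xi R}p(R)|\lesssim R^{-2}(|a|+|\beta|).
\end{equation}
With $\eta=(p+q)/2$, we claim that uniformly in $\xi$
\begin{equation}\label{symbol}
 |a|+|\beta|\lesssim|\ell|+\left|\int\eps\varphi\right|+\left|a-\int\eta\varphi\right| .
\end{equation}
Adding and subtracting the equations gives
\[
 i\xi\eta=-L\eps,\qquad\eta=i\xi\eps+aZ,\qquad\hbox{hence}\qquad L\eta=\xi^2\eta.
\]
Normalize $|a|+|\beta|=1$. As $|\xi|\to\infty$, the second identity gives $\sup|\eps|\lesssim|\xi|^{-1}$, and then the first gives $\int\eta\varphi\to0$. Moreover
\[
 \ell-\beta=-\int_0^\infty e^{-i\xi y}(V\eps-aZ')\dd y\to0.
\]
Both limits are uniform in $(a,\beta)$, so \eqref{symbol} holds for large $|\xi|$. The right side of \eqref{symbol} is continuous in $(\xi,a,\beta)$. It thus remains to show that it vanishes only if $a=\beta=0$. Suppose that it vanishes.
\begin{itemize}
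\item If $\xi=0$, then $\eta=aZ$ and $\eps=cZ$ for some $c$. Thus $a=\ell=0$ and $c=\int\eps\varphi=0$, so $\beta=\eps'(0)=0$.
\item If $\xi\neq0$, then $\eta$ is a constant multiple of a real function, since $L\eta=\xi^2\eta$ and $\eta(0)=0$. Therefore
\[
 \xi^2|\eta|^2+|\eta'|^2=|i\xi\eta+\eta'|^2=|i\xi p+aZ'|^2\to0,\qquad y\to\infty.
\]
The derivative of the left side is bounded by $V/|\xi|$ times the left side, and $V\in L^1$. Hence $\eta=0$. It follows that $a=0$, $\eps=0$ and $\beta=0$.
\end{itemize}
This proves \eqref{symbol}. By \eqref{tail} we may replace $\ell$ there by $p(R)$ if $R$ is large. The lemma now follows from the Fourier transform in $t$, the bound on the effect of sources, Cauchy-Schwarz in $r$ and Plancherel's theorem.
\end{proof}

\begin{proposition}\label{prop reverse}
Assume that $\inf\lambda>0$. If $U\in X$ and $a\in L^2$ satisfy \eqref{system}, then
\[
 \|U\|_X+\|a\|_{L^2}\lesssim\|p_\infty\|_{L^2}+\|(h_1,h_2)\|_{L^2}+\|G\|_S .
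\]
The constant does not depend on $\lambda$.
\end{proposition}
\begin{proof}
Subtract the solution given by Proposition \ref{prop outwards} for $a=\beta=0$ and the source $G$. This changes $p_\infty,h_1,h_2$ by $O(\|G\|_S)$ in $L^2$, so we may assume $G=0$. Then $\|U\|_X\lesssim B:=\|(a,\beta)\|_{L^2}$, and it suffices to estimate $B$.

Let $1\ll R\ll\Theta\ll\kappa^{-1}$. Choose times $t_j$, $j\in\mathbb Z$, with $t_{j+1}=t_j+\Theta\mu_j$, where $\mu_j=\lambda(t_j)$. On $I_j=[t_j-3\Theta\mu_j,t_j+3\Theta\mu_j]$ we have $|\lambda/\mu_j-1|\leq3\kappa\Theta$. In particular the $I_j$ have bounded overlap. Fix $\theta\in C_c^\infty((-1,2))$ equal to $1$ on $[0,1]$, and put $\theta_j(t)=\theta((t-t_j)/(\Theta\mu_j))$.

The pair $(\theta_jU,\theta_ja)$ solves the system with constant scale $\mu_j$. Its sources vanish for $t\notin\operatorname{supp}\theta_j$ and satisfy
\[
 |F_1|+|F_2|\lesssim(\Theta\mu_j)^{-1}(|p|+|q|)+\kappa\Theta\mu_j^{-1}(m+|a|).
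\]
If $t\in\operatorname{supp}\theta_j$ and $r\leq R\mu_j$, then $t\pm r\in I_j$. Hence
\[
 (R\mu_j)^{1/2}\|(F_1,F_2)\|_{L^2(r\leq R\mu_j)}\lesssim\frac R\Theta\|p^\sharp+q^\sharp\|_{L^2(I_j)}+\kappa\Theta R\,\big\|m+|a|\big\|_{L^2(I_j)}.
\]
The functions $h_1,h_2$ of this frozen system differ from $\theta_jh_1,\theta_jh_2$ by $O(\kappa\Theta\,m\mathbf 1_{I_j})$.

Let $g(s)$ be the integral of $|V_\lambda\eps|+|a\,\partial_rZ_\lambda|$ over the part of the line $t+r=s$ where $r\geq R\lambda(t)/2$. This part is a half-line, so
\[
 |p(R\mu_j,t)|\leq(|p_\infty|+g)(t+R\mu_j),\qquad t\in\operatorname{supp}\theta_j.
\]
By \eqref{linear terms} and Lemma \ref{lemma source}(b), $\|g\|_{L^2}\lesssim R^{-2}B$. We apply Lemma \ref{lemma frozen} for each $j$, square, and sum. The result is
\[
 B\lesssim\|p_\infty\|_{L^2}+\|(h_1,h_2)\|_{L^2}+\left(R^{-2}+R/\Theta+\kappa\Theta R\right)B.
\]
The last term is absorbed by choosing $R$, $\Theta$ and $\kappa$ in this order.
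\end{proof}

\section{Solutions close to a ground state}

Suppose that $\|\psi_0'-Q_{\alpha_0}'\|_{L^2}$ is small. Since $\int Z\varphi=1$, the implicit function theorem and scaling give a unique $\alpha$, with $\alpha/\alpha_0$ close to $1$, such that
\begin{equation}\label{orth}
 \int_0^\infty(\psi_0-Q_\alpha)\,\varphi(r/\alpha^2)\dd r=0.
\end{equation}
Because $\operatorname{supp}\varphi\subset(1,2)$, it satisfies
\begin{equation}\label{mod close}
 |\alpha/\alpha_0-1|\lesssim\|\psi_0'-Q_{\alpha_0}'\|_{L^2(0,2\alpha_0^2)}.
\end{equation}

\subsection{An a priori estimate}

\begin{proposition}\label{prop apriori}
There is $\delta_0>0$ with the following property. Let $I=[t_1,t_2]$, and let $\vec\psi\in C(I;\Hc)$ solve \eqref{eq psi} with $r^{-4}\psi^5\in L^1(I;L^2)$. Assume that
\[
 \sup_{t\in I}\inf_{\alpha>0}\|\vec\psi(t)-(Q_\alpha,0)\|_\Hc+\|F\|_{L^1(I;L^2)}\leq\delta\leq\delta_0,
\]
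and define $\alpha(t)$ by \eqref{orth}. Then $\alpha\in C^1(I)$, $|\lambda'|\lesssim d\lesssim\delta$, and
\[
 \|\alpha'\|_{L^2(I)}+\|U\|_{X([0,\infty)\times I)}\lesssim\delta.
\]
\end{proposition}
\begin{proof}
We have $d\lesssim\delta$ by \eqref{mod close}, and $\alpha\in C^1$ by the implicit function theorem. On $I$ we have $h_1=0$. Differentiating \eqref{orth} and using $\lambda'=2\alpha a$ gives
\[
 h_2=-\lambda'\lambda^{-2}\int_0^\infty\eps\,\frac r\lambda\varphi'(r/\lambda)\dd r=O(d\,|a|).
\]
Since $|a-h_2|\lesssim d/\alpha$, we obtain $|\lambda'|\lesssim d$. Thus $|\lambda'|\leq\kappa$ if $\delta_0$ is small.

Extend $\alpha$ by constants, and $(\eps,\eta)$ by free waves, on both sides of $I$. The extension $U$ belongs to $X$. Indeed, $\psi$ has a source in $L^1(I;L^2)$, so Lemma \ref{lemma source}(a) applies to $\psi_t\pm\psi_r$, while $|\partial_rQ_{\alpha(t)}|\leq C_I\langle r\rangle^{-3}$ on $I$. Outside $I$ the system \eqref{system} holds with $a=0$ and $G=-V_\lambda\eps$. The bound for free waves gives
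\[
 \|p_\infty\|_{L^2}+\|m\|_{L^2(\Rm\setminus I)}\lesssim\delta.
\]
The times outside $I$ therefore contribute $O(\delta)$ to $\|(h_1,h_2)\|_{L^2}$ and to $\|G\|_S$. Proposition \ref{prop reverse} and Lemma \ref{lemma source} now yield
\[
 \|m\|_{L^2(I)}+\|U\|_X+\|a\|_{L^2}\lesssim\delta+\delta\|a\|_{L^2}+\|m\|_{L^2(I)}^2.
\]
The same holds for every subinterval $[t_1,t]$. The norm $\|m\|_{L^2(t_1,t)}$ is continuous in $t$ and vanishes at $t_1$, so a continuity argument completes the proof.
\end{proof}

\subsection{The reflection formula}

\begin{proposition}\label{prop reflection}
In the setting of Proposition \ref{prop apriori}, let $s_1<s_2$ with $s_2\in I$, and assume that $F=0$ in
\[
 D=\{(r,t):\ r\geq0,\ t\geq t_1,\ s_1+r\leq t\leq s_2-r\}.
\]
If $s_1\geq t_1$, put $b=0$. If $s_1<t_1$, assume that $\eta=0$ on the bottom side of $D$, let $b$ be the maximum of $|\eps|$ on that side, and put $\alpha(s)=\alpha(t_1)$ for $s<t_1$. Let
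\[
 \bar\alpha=\max_{[s_1,s_2]}\alpha,\qquad\delta_D=\|U\|_{X(D)}+\|\alpha'\|_{L^2(s_1,s_2)}.
\]
Then for all $(r,t)\in D$,
\[
 |2\eps(r,t)+2\alpha(t)-\alpha(t+r)-\alpha(t-r)|\lesssim\delta_D\,\bar\alpha+b.
\]
In particular $|\psi|\lesssim\bar\alpha+b$ in $D$.
\end{proposition}
\begin{proof}
Consider the one-form
\begin{align*}
 \omega&=Z_\lambda\eta\dd r+(Z_\lambda\eps_r-\eps\,\partial_rZ_\lambda)\dd t\\
 &=\tfrac12Z_\lambda p\dd(t+r)-\tfrac12Z_\lambda q\dd(t-r)-\eps\,\partial_rZ_\lambda\dd t.
\end{align*}
From $\eta_t=\eps_{rr}+V_\lambda\eps+N(\eps)$ and $LZ=0$ we get
\[
 {\rm d}\omega=\big(\eta\,\partial_tZ_\lambda+Z_\lambda N(\eps)\big)\dd t\wedge{\rm d}r.
\]
Fix $(r,t)\in D$. We apply Stokes' formula in the triangle with vertices $(0,t-r)$, $(r,t)$, $(0,t+r)$, cut at time $t_1$ if necessary. This is legitimate, by Fubini's theorem in the null variables, because $p$ and $q$ are absolutely continuous along their characteristics.

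\emph{Boundary terms.} The form $\omega$ vanishes on the axis and on the bottom side. Since $\eps_t=\eta-aZ_\lambda$, on the two null sides we have
\begin{align*}
 \omega&={\rm d}(\eps+\alpha)+\big[(Z_\lambda-1)(p+a)-\eps\,\partial_rZ_\lambda\big]\dd t,& &t-r=\hbox{const};\\
 \omega&=-{\rm d}(\eps+\alpha)+\big[(1-Z_\lambda)(q+a)-\eps\,\partial_rZ_\lambda\big]\dd t,& &t+r=\hbox{const}.
\end{align*}
By \eqref{decay}, $|Z_\lambda-1|+r|\partial_rZ_\lambda|\lesssim\langle r/\bar\alpha^2\rangle^{-2}$. The $L^2$ norms of $p+a$ on the first side and of $q+a$ on the second are $O(\delta_D)$, and $|\eps|\lesssim\delta_Dr^{1/2}$. So the brackets contribute $O(\delta_D\bar\alpha)$, and the boundary integral equals
\[
 2\eps(r,t)+2\alpha(t)-\alpha(t+r)-\alpha(t-r)+O(\delta_D\bar\alpha+b).
\]

\emph{Interior terms.} We have $|\partial_tZ_\lambda|\lesssim|a|\alpha^{-1}\langle r/\lambda\rangle^{-2}$ and
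\[
 |N(\eps)|\lesssim m^2\left(rW_\lambda^3+r^{-2}|\eps|^3\right).
\]
On each time slice of $D$, \eqref{pointwise} and Hardy's inequality give
\[
 \int\big(|\eta\,\partial_tZ_\lambda|+|N(\eps)|\big)\dd r\lesssim\alpha|a|m+\alpha m^2+\delta_D^2m^2\sup_D|\eps|.
\]
We integrate in time with the help of \eqref{md} and obtain
\[
 |2\eps(r,t)+2\alpha(t)-\alpha(t+r)-\alpha(t-r)|\lesssim\delta_D\bar\alpha+b+\delta_D^4\sup_D|\eps|.
\]
By Proposition \ref{prop apriori}, $\delta_D\lesssim\delta_0$. Taking the supremum over $D$ thus gives $\sup_D|\eps|\lesssim\bar\alpha+b$, and the first claim follows. The second follows from $0\leq Q_\alpha\leq\alpha$.
\end{proof}

\section{The bubble size}

From now on, in the finite-time case we replace $t$ by $T_+-t$. The solution is then defined for small $t>0$ and blows up as $t\to0^+$. With $\psi^v=rv$ we have
\begin{equation}\label{cone}
 \psi=\psi^v\quad\hbox{for } r\geq t,\qquad A(s)=2\psi^v(s/2,s/2).
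\end{equation}
We write $t_*$ for the limiting time $0^+$ or $+\infty$. In both cases the $\Hc_{t/2}$ norm of a free wave tends to zero as $t\to t_*$. Theorem \ref{thm DKM} therefore gives
\begin{equation}\label{local resolution}
 \Big\|\vec\psi(t)-\sum_{j=1}^J\zeta_j(rW_{\lambda_j(t)},0)\Big\|_{\Hc_{t/2}}\to0,\qquad t\to t_*.
\end{equation}
Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\chi_\rho=\chi(r/\rho)$. Then $\chi_\rho\psi$ solves \eqref{eq psi} with
\begin{equation}\label{cutoff}
 F=-\chi_\rho''\psi-2\chi_\rho'\psi_r+(\chi_\rho-\chi_\rho^5)r^{-4}\psi^5.
\end{equation}
We first recover the theorem of \cite{multi}.

\begin{lemma}\label{lemma one bubble}
In Theorem \ref{thm DKM} we have $J\leq1$.
\end{lemma}
\begin{proof}
Suppose that $J\geq2$ and, without loss of generality, $\zeta_J=1$. Take $t_n\to t_*$, put $\mu_n=\lambda_{J-1}(t_n)=o(t_n)$, and let
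\[
 \psi_n(r,t)=\mu_n^{-1/2}\psi(\mu_nr,t_n+\mu_nt),\qquad|t|\leq1.
\]
Note that $Q_\alpha\to0$ locally uniformly as $\alpha\to0$ or $\infty$. By \eqref{local resolution}, $\psi_n(\cdot,0)\to\zeta_{J-1}Q$ locally uniformly, and $\partial_t\psi_n\to0$ in $L^2_{\rm loc}([0,\infty))$ uniformly in $t$. Hence $\psi_n(\cdot,t)\to\zeta_{J-1}Q$ in $L^2_{\rm loc}$, uniformly in $t$. Comparing with \eqref{local resolution} along any sequence of times in $[-1,1]$, we see that one rescaled scale tends to $1$ and the others leave every compact subset of $(0,\infty)$. If $k_n(t)$ is the number of rescaled scales below $1/2$, then uniformly in $t$
\[
 \int_0^1|\partial_r\psi_n|^2\dd r=k_n(t)\int_0^\infty|Q'|^2\dd r+\int_0^1|Q'|^2\dd r+o(1).
\]
The left side is continuous in $t$, so $k_n(t)=k_n(0)=1$ for large $n$. Thus, uniformly for $|t|\leq1$,
\[
 \vec\psi_n(t)=(Q_{\alpha_n(t)}+\zeta_{J-1}Q,0)+o(1)\quad\hbox{in }\Hc_1,\qquad\alpha_n(t)\to0.
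\]

Fix a small $\rho>0$ and consider $\chi_\rho\psi_n$ on $I=[-\rho,\rho]$. Since $|Q'|\lesssim1$, both its distance to $(Q_{\alpha_n(t)},0)$ and the $L^1L^2$ norm of \eqref{cutoff} are $O(\rho^{1/2})+o(1)$. Proposition \ref{prop reflection} applies with $s_1=-\rho$ and $s_2=\rho$. Together with \eqref{mod close} it gives $|\psi_n(\rho,0)|\lesssim\sup\alpha_n\to0$. This contradicts $|\psi_n(\rho,0)|\to Q(\rho)>0$.
\end{proof}

\begin{proposition}\label{prop necessary}
Let $J=1$ and $\zeta_1=1$. There is a positive $C^1$ function $\alpha$ such that $\alpha^2/\lambda_1\to1$ and $\alpha'\in L^2$ near $t_*$. If $t_*=0^+$, then also $u(0,t)-\sqrt3/\alpha\in L^2$ near $0$, and
\begin{equation}\label{neumann}
 2\psi(r,t)=\alpha(t+r)+\alpha(t-r)+o\big(\alpha^*(t+r)\big),\qquad t\to0^+,
\end{equation}
uniformly for $t/3\leq r\leq t$. Here $\alpha(0)=0$ and $\alpha^*(s)=\max_{[0,s]}\alpha$.
\end{proposition}
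\begin{proof}
Let first $t_*=+\infty$. Choose a free wave $\psi^1$ with data in $C_c^\infty((0,\infty))$ within $\delta_0/4$ of $ru_L$ in $\Hc$. It is bounded and supported in a strip $|r-t|\leq C$. The function $\psi-\psi^1$ solves \eqref{eq psi} with $F=r^{-4}[\psi^5-(\psi-\psi^1)^5]$. Since $|\psi|\leq Cr^{1/2}$, we have $\|F(t)\|_{L^2}\leq Ct^{-2}$. So Proposition \ref{prop apriori} applies on all compact subintervals of some $[t_0,\infty)$, and $\alpha'\in L^2(t_0,\infty)$. By \eqref{mod close} and \eqref{local resolution}, $\alpha^2/\lambda_1\to1$.

Now let $t_*=0^+$. By Hardy's inequality we can fix $\rho$ so that $\|\chi_\rho\vec\psi^v(0)\|_\Hc\leq\delta_0/4$. The term \eqref{cutoff} is bounded in $L^2_r$ uniformly for small $t$, and $(1-\chi_\rho)rW_{\lambda_1(t)}\to0$ in the energy norm. So Proposition \ref{prop apriori} applies to $\chi_\rho\psi$ on all compact subintervals of some $(0,t_0]$ with $t_0<\rho$. By monotone convergence,
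\[
 \|\alpha'\|_{L^2(0,t_0)}+\|U\|_{X([0,\infty)\times(0,t_0])}<\infty.
\]
In particular $\beta=p(0,\cdot)\in L^2$. As before $\alpha^2/\lambda_1\to1$.

We apply Proposition \ref{prop reflection} with $s_2=t+r$ and let $s_1\to0^+$; the case $r=t$ follows by continuity. All characteristics which meet $D$ have their parameter in $(0,s_2]$. Hence $\delta_D$ is bounded by the sum of the $L^2(0,s_2)$ norms of $p^\sharp$, $q^\sharp$ and $\alpha'$, which tends to zero with $s_2$. Finally, for $r\geq t/3$ we have $r/\lambda(t)\to\infty$, so $\eps+\alpha(t)=\psi+o(\alpha(t))$ by \eqref{decay}. This proves \eqref{neumann}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm law}]
By Lemma \ref{lemma one bubble}, $J=1$. Replacing $u$ by $-u$, we may assume $\zeta_1=1$. Taking $r=t=s/2$ in \eqref{neumann} and using \eqref{cone} gives $A(s)=\alpha(s)+o(\alpha^*(s))$. It follows that $A^*/\alpha^*\to1$, and in particular $A^*>0$. Since $\lambda_1^{1/2}=(1+o(1))\alpha$, the theorem follows.
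\end{proof}

\section{Construction of solutions}

\subsection{Prescribed scale}

\begin{proof}[Proof of Theorem \ref{thm rates}]
The necessity of the conditions is Proposition \ref{prop necessary}. We turn to existence.

\emph{Step 1: regularization.} In the finite-time case let $\alpha_0>0$ on $(0,t_0]$, with $\alpha_0(0)=0$ and $\alpha_0'\in L^2$, and let $\beta_0\in L^2$. After decreasing $t_0$, both $L^2$ norms are as small as we wish. Then $\alpha_0(t)^2<t$, and the times $t_{j+1}=t_j-\alpha_0(t_j)^2$ are positive. They tend to $0$, since their limit is a zero of $\alpha_0$. Let $\alpha$ be the piecewise linear interpolation of $\alpha_0$ at these times. Put $I_j=[t_{j+1},t_j]$ and $\gamma_j=\|\alpha_0'\|_{L^2(I_j)}$. The oscillation of $\alpha_0$ on $I_j$ is at most $\gamma_j\alpha_0(t_j)$. Therefore
\[
 \sup_{I_j}\big(|\alpha/\alpha_0-1|+|\lambda'|\big)+\|\alpha'\|_{L^2(I_j)}+\|\alpha^{-1}-\alpha_0^{-1}\|_{L^2(I_j)}\lesssim\gamma_j .
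\]
Extend $\alpha$ by $0$ for $t\leq0$ and by a constant for $t\geq t_0$. Let $\beta=\beta_0+\sqrt3(\alpha_0^{-1}-\alpha^{-1})$ on $(0,t_0)$, and $\beta=0$ elsewhere.

In the global case we start from a large $t_0$, use the times $t_{j+1}=t_j+\alpha_0(t_j)^2$, extend $\alpha$ by a constant to the left, and take $\beta=0$. In both cases $|\lambda'|\leq\kappa$, the number $\delta=\|\alpha'\|_{L^2}+\|\beta\|_{L^2}$ is small, and $\alpha/\alpha_0\to1$ as $t\to t_*$.

\emph{Step 2: fixed point.} Map $\tilde U\in X$ to the solution of \eqref{system} with $a=\alpha'$ and $G=N(\tilde\eps)$. By Lemma \ref{lemma source} and \eqref{md}, for small $U,\tilde U$,
\[
 \|N(\eps)-N(\tilde\eps)\|_S\lesssim(\|U\|_X+\|\tilde U\|_X)\|U-\tilde U\|_X.
\]
By Proposition \ref{prop outwards}, the map is a contraction of a ball of radius $C\delta$. Let $U$ be its fixed point and $\psi=Q_\alpha+\eps$, for $t>0$. Subtracting the two transport equations and integrating from $r=0$ gives $\eps_t=\eta-aZ_\lambda$, that is, $\psi_t=\eta$. Adding them gives \eqref{eq psi} with $F=0$. Moreover $\vec\psi$ is continuous in $\Hc$, and $u=\psi/r$ satisfies $\|u(t)\|_{L^\infty}\lesssim\alpha^{-1}+m$. By \eqref{interp}, $u$ is a solution of (CP1) for $t>0$.

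\emph{Step 3: asymptotics.} In the finite-time case, $\vec\psi(t)-(Q_{\alpha(t)},0)\to(\eps,\eta)(0)$ in $\Hc$ and $\alpha(t)\to0$ as $t\to0^+$. This is a type II blow-up with scale $\alpha^2$ and trace $\sqrt3/\alpha_0+\beta_0$. In the global case, $\|p(t)\|_{L^2}\leq\|p^\sharp\|_{L^2(t,\infty)}\to0$, and $q(r,t)-q_\infty(t-r)\to0$ in $L^2_r$ by dominated convergence. Thus $(\eps,\eta)$ is asymptotic to the free wave $(-q_\infty(t+r),q_\infty(t-r))$. Also $\alpha^2=o(t)$, since $\alpha'\in L^2$. In both cases the resolution is unchanged if the scale is multiplied by $1+o(1)$.

\emph{Step 4: uniqueness in (c).} Let $u,\tilde u$ have the same trace on $(0,s_2]$, and let $w=r(u-\tilde u)$. The pair $U=(w_t+w_r,w_t-w_r)$ vanishes on the axis and has source $r(u^5-\tilde u^5)$. Let $0<s_1<s_2$ and $D=\{s_1+r\leq t\leq s_2-r,\ r\leq\rho\}$. By Lemma \ref{lemma source}(a), \eqref{interp} and \eqref{md},
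\[
 \|U\|_{X(D)}\lesssim\left(\|\mathbf 1_Du\|_{L^5L^{10}}^4+\|\mathbf 1_D\tilde u\|_{L^5L^{10}}^4\right)\|U\|_{X(D)}.
\]
So $w=0$ in $D$ if $\rho$ is small. In the rest of the triangle the source is bounded by $C|w|$, and Gronwall's inequality in $r$ gives $w=0$. Finally we let $s_1\to0^+$.
\end{proof}

\subsection{Prescribed radiation part}

We recall some standard spectral facts; see \cite{threshold,uLlambda}. With the Dirichlet condition, $L$ has exactly one negative eigenvalue $-\nu^2$, $\nu>0$. Its eigenfunction $Y$ decays exponentially and $\int YZ=0$. The kernel of $L$ in the energy space is spanned by $Z$. Since $\int Z\varphi\neq0$ and the potential term is compact, it follows that
\begin{equation}\label{coercive}
 \int|f'|^2\leq C_1\int(|f'|^2-Vf^2)+C_2\left(\int fY\right)^2\quad\hbox{if }f(0)=0,\ \int f\varphi=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm converse}]
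We may assume $\zeta=1$, so that $A\geq cA^*>0$ on some $(0,t_0]$, with $0<c\leq1$. Fix $\delta>0$ much smaller than $c$ and $\delta_0$. After multiplying the data $\vec\psi^v(0)$ by $\chi_\rho$ with $\rho$ small, we may assume that $\psi^v$ is global and $\sup_t\|\vec\psi^v(t)\|_\Hc\leq\delta$. If $t_0<\rho/4$, this does not change $A$ on $(0,t_0]$. The solution we construct will equal $\psi^v$ for $r\geq t$, so at the end we can restore the original $\psi^v$ in that region.

\emph{Step 1: initial data.} For large $n$ let $2t_n$ be the last point of $(0,t_0)$ at which $A=1/n$. Then $t_n\to0$ and $A\geq1/n$ on $[2t_n,t_0]$. We have $A(s)=o(s^{1/2})$ by Cauchy-Schwarz. Hence there is $\alpha_n$ with
\[
 Q_{\alpha_n}(t_n)=\frac1{2n}=\psi^v(t_n,t_n),\qquad\alpha_n=\frac{1+o(1)}{2n},\qquad\alpha_n^2=o(t_n).
\]
Fix $\varphi_1\in C_c^\infty((0,\infty))$ with $\int\varphi_1Y=1$ and $\int\varphi_1\varphi=0$. For $|\sigma|\leq2\delta$ we solve \eqref{eq psi}, with $F=0$, forward from the data
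\[
 \vec\psi(t_n)=\left\{\begin{array}{ll}\big(Q_{\alpha_n}+\sigma\alpha_n\varphi_1(r/\alpha_n^2),\,0\big),&r<t_n;\\ \vec\psi^v(t_n),&r>t_n.\end{array}\right.
\]
Then $\psi=\psi^v$ for $r\geq t\geq t_n$. For large $n$, \eqref{orth} gives $\alpha(t_n)=\alpha_n$ and $d(t_n)\lesssim\delta$.

\emph{Step 2: choice of $\sigma$.} Define
\[
 b_\pm(t)=\alpha^{-3}\int\eps\,Y(r/\lambda)\dd r\pm\frac1{\nu\alpha}\int\eta\,Y(r/\lambda)\dd r.
\]
Then $b_\pm(t_n)=\sigma+o(1)$ as $n\to\infty$. Let $T_\sigma$ be the supremum of the times $t\leq t_0$ such that on $[t_n,t]$ the solution exists, has distance less than $\delta_0$ from $\{(Q_\alpha,0)\}$, and satisfies $|b_\pm|<3\delta$. The conserved energy $E=\int(\frac12\psi_t^2+\frac12\psi_r^2-\frac16r^{-4}\psi^6)\dd r$ has the expansion
\[
 E=E(Q,0)+\frac12\int(\eta^2+\eps_r^2-V_\lambda\eps^2)\dd r+O(d^3).
\]
At $t_n$ this gives $E=E(Q,0)+O(\delta^2)$. By \eqref{coercive}, $d\lesssim\delta$ on $[t_n,T_\sigma)$, provided $\delta_0$ is small. Using $\int YZ=0$, $LY=-\nu^2Y$ and $|\lambda'|\lesssim d$, we compute
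\[
 \lambda b_\pm'=\pm\nu b_\pm+O(\delta^2).
\]
Consequently $|b_-|\leq5\delta/2$, and $|b_+|$ is increasing once it exceeds $\delta$. The two sets
\[
 \{\sigma\in[-2\delta,2\delta]:\ \pm b_+(t)>\delta\hbox{ for some }t\in[t_n,T_\sigma)\}
\]
are therefore disjoint. They are relatively open by continuous dependence, and they contain $\pm2\delta$ respectively. We fix $\sigma$ outside both and write $T=T_\sigma$. Then $|b_+|\leq\delta$, so $T<t_0$ is possible only if the solution blows up at $T$.

\emph{Step 3: control of the scale.} By Proposition \ref{prop apriori}, the $L^2(t_n,T)$ norms of $\alpha'$ and $m$ are $O(\delta)$. In particular $\alpha(t)\lesssim\delta t^{1/2}$, so $Q_{\alpha(t)}(t)=(1+O(\delta))\alpha(t)$. For $s\in(t_n,T)$ we apply Proposition \ref{prop reflection} with $t_1=t_n$, $s_1=0$, $s_2=s$ and $b\lesssim\delta\alpha_n$. We use the point $(s-t_n,t_n)$ if $s<2t_n$, and the point $(s/2,s/2)$ otherwise. This gives
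\[
 |\alpha(s)-A_n(s)|\lesssim\delta\max_{[t_n,s]}\alpha,\qquad A_n(s)=\left\{\begin{array}{ll}\alpha_n,&s<2t_n;\\A(s)-\alpha_n,&s\geq2t_n.\end{array}\right.
\]
By the choice of $t_n$ we have $A/3\leq A_n\leq A$ and $\alpha_n\leq A$ on $[2t_n,t_0]$. Hence
\[
 \max_{[t_n,s]}\alpha\leq2\sup_{[t_n,s]}A_n\leq6c^{-1}A_n(s).
\]
Since $\delta\ll c$, we conclude that $A_n/2\leq\alpha\leq2A_n$ on $[t_n,T)$. Now $\|u(t)\|_{L^\infty}\lesssim\alpha^{-1}+m$ and \eqref{interp} show that $u\in L^5L^{10}$ up to time $T$. Thus $T=t_0$.

\emph{Step 4: the limit.} Call these solutions $\psi^{(n)}$ and their parameters $\alpha^{(n)}$. They are bounded in $L^\infty\Hc$ and in $H^1$ respectively, hence uniformly H\"older continuous. Along a subsequence they converge locally uniformly for $0<t<t_0$. The limits satisfy $A/6\leq\alpha\leq2A$, and $\psi=\psi^v$ for $r\geq t$. The $L^5L^{10}$ bounds of Step 3 are uniform on compact time intervals. So $\psi$ solves \eqref{eq psi} with $F=0$ and nonlinearity in $L^1_{\rm loc}L^2$, and $u=\psi/r$ is a solution of (CP1). By weak lower semicontinuity,
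\[
 \|\vec\psi(t)-(Q_{\alpha(t)},0)\|_\Hc\lesssim\delta.
\]
As $\alpha(t)\to0$, the solution is bounded but has no strong limit as $t\to0^+$. It is therefore a type II blow-up solution. Its weak limit is $\vec\psi^v(0)$, so its radiation part is $u_L$. The sign and the scale are given by Theorem \ref{thm law}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor energy}]
Let $(\psi_0,\psi_1)=\vec\psi^v(0)$ and $e(\tau)=\|(\psi_0,\psi_1)\|_{\Hc_\tau}^2$. Replacing the data by $(\psi_0(\tau),0)$ for $r>\tau$ does not change $A$ on $(0,\tau]$. By the small data theory, the nonlinearity of the new solution is $O(e(\tau)^{5/2})$ in $L^1L^2$. D'Alembert's formula gives
\[
 A(s)=\int_0^s(\psi_0'+\psi_1)\dd r+O\big(\tau^{1/2}e(\tau)^{5/2}\big),\qquad s\leq\tau.
\]
Hence $A^*(\tau)^2\leq(2+o(1))\tau e(\tau)$, and the inequality follows from Theorem \ref{thm law}. If $(\psi_0,\psi_1)=(r,1)$ near $r=0$, then $e(\tau)=2\tau$ and $A(\tau)=2\tau+O(\tau^3)$. Theorem \ref{thm converse} gives a solution with scale $(4+o(1))\tau^2$, which attains the constant.
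\end{proof}

\section{Quantization for smooth solutions}

We prove Theorem \ref{thm smooth}. In this section the constants in $O(\cdot)$ may depend on the solution. We assume $\zeta_1=1$ and take $\alpha$ from Proposition \ref{prop necessary}. Write $\psi(r,t)=\Psi(z,s)$ with $z=t-r$ and $s=t+r$. For a small $s_0$ let
\[
 \Gamma=\{(z,s):\ 0<s\leq s_0,\ 0\leq z\leq s/2\}.
\]
By persistence of regularity $\Psi$ is smooth on $\Gamma$, and
\begin{equation}\label{null eq}
 \Psi_{zs}=4(s-z)^{-4}\Psi^5.
\end{equation}
In $\Gamma$ we have $t/3\leq r\leq t$. So \eqref{neumann} gives
\begin{equation}\label{key}
 |\Psi(z,s)|\leq2\alpha^*(s),\qquad\alpha(z)=2\Psi(z,2z)-2\Psi(0,2z)+o\big(\alpha^*(2z)\big).
\end{equation}
We use two elementary observations.
\begin{itemize}
\item[(i)] If $\alpha(z)=O(z^k)+o(\alpha^*(2z))$, then $\alpha^*(z)=O(z^k)$. Indeed, $\alpha^*(z)\leq Cz^k+2^{-k-1}\alpha^*(2z)$ for small $z$, and this can be iterated.
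\item[(ii)] If $|\partial_s\partial_z^j\Psi|\leq g(s)$ on $\Gamma$ with $g\in L^1$, then $\partial_z^j\Psi$ is bounded and has a limit $c_j$ at the vertex of $\Gamma$. To see this, integrate from $s_0$ and use dominated convergence.
\end{itemize}
For $k\geq1$ let $(P_k)$ be the following statement: $\partial_z^j\Psi=O(s^{k-j})$ on $\Gamma$ for $0\leq j\leq k$, the limit $c_k$ exists, and
\[
 \alpha(z)=\frac{2c_k}{k!}z^k+o(z^k).
\]

\paragraph{Proof of $(P_1)$} Let $\theta>0$ be small. Since $\alpha^*(s)=o(s^{1/2})$, we can choose $s_0$ so that $\alpha^*(s)^4\leq\theta s^2$ for $s\leq s_0$, and so that the error in \eqref{key} is at most $\theta\alpha^*(2z)$. Integrating \eqref{null eq} over $[0,z]\times[2z,s_0]$ and using \eqref{key}, we obtain
\[
 \alpha(z)\leq C_0z+C\theta z\int_{2z}^{s_0}\frac{\alpha^*(s)}{s^2}\dd s+\theta\alpha^*(2z),\qquad z\leq s_0/2.
\]
Here $C$ is absolute, and $C_0$ depends on $\Psi_z(\cdot,s_0)$. For $\gamma>0$ the number
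\[
 K_\gamma=\sup_{0<z\leq s_0}\frac{\alpha(z)}{z^{3/4}+\gamma}
\]
is finite. The inequality above gives $K_\gamma\leq C_0'+C'\theta K_\gamma$, where $C'$ is absolute and $C_0'$ is independent of $\gamma$. Taking $C'\theta\leq1/2$ and letting $\gamma\to0$ yields $\alpha^*(z)=O(z^{3/4})$. Thus $\Psi_{zs}=O(s^{-1/4})$, and (ii) applies with $j=1$. By \eqref{key},
\[
 \alpha(z)=2c_1z+o(z)+o(\alpha^*(2z)).
\]
Now (i) and the first part of \eqref{key} give $(P_1)$.

\paragraph{The induction step} Assume $(P_k)$ and $c_k=0$. Differentiating \eqref{null eq} gives
\[
 \partial_s\partial_z^j\Psi=O(s^{5k-3-j}),\qquad1\leq j\leq k+1.
\]
All these exponents are nonnegative. By (ii), $\partial_z^{k+1}\Psi$ is bounded and has a limit $c_{k+1}$. For $1\leq j\leq k$ we have $\partial_z^j\Psi(0,s)\to0$ as $s\to0$, by $(P_k)$ and $c_k=0$. Integrating from $s=0$ gives
\[
 \partial_z^j\Psi(0,s)=O(s^{5k-2-j})=o(s^{k+1-j}),\qquad1\leq j\leq k.
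\]
Taylor's formula in $z$ now shows that $\partial_z^j\Psi=O(s^{k+1-j})$ on $\Gamma$ for $1\leq j\leq k+1$, and
\[
 \Psi(z,2z)-\Psi(0,2z)=\frac{c_{k+1}}{(k+1)!}z^{k+1}+o(z^{k+1}).
\]
By \eqref{key} and (i) we obtain the required expansion of $\alpha$, and also $\Psi=O(s^{k+1})$. This proves $(P_{k+1})$.

\paragraph{Conclusion} If the induction reaches an index $k$ with $c_k\neq0$, then $\lambda_1=(1+o(1))\alpha^2$ gives the first alternative of Theorem \ref{thm smooth}, with $c=(2c_k/k!)^2$. Otherwise $(P_k)$ holds for all $k$, which gives the second alternative. \qed

\end{document}
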